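\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\kK}{{\mathcal K}}
\newcommand{\nN}{{\mathcal N}}
\newcommand{\rR}{{\mathcal R}}
\newcommand{\sm}{{\setminus}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Generalized cluster complexes and Milnor fibers]
{Generalized cluster complexes are spines of Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a finite irreducible reflection group with root system $\Phi$
and Coxeter number $h$. A generic $W$-invariant polynomial of degree
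$mh+2$ defines an isolated singularity on the orbit space of $W$. We
embed the generalized cluster complex $\Delta^m(\Phi)$ in its Milnor
fiber as a deformation retract, so that the Fomin-Reading rotation
becomes the monodromy. The positive part $\Delta^m_+(\Phi)$ plays the
same role in degree $mh$. Both results rest on an explicit piecewise
linear model, built from noncrossing partitions, for an invariant of
degree $b+1$. For Weyl groups this model exists for every $b$ coprime
to $h$. The proofs are case-free.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Fix an irreducible finite root system $\Phi$ of rank $n \ge 2$, with
reflection group $W$, Coxeter number $h$ and exponents $e_1,\dots,e_n$,
and a positive integer $m$. To these data S.~Fomin and N.~Reading
\cite{FR} attached a simplicial complex $\Delta^m(\Phi)$ and an
automorphism $\rR_m$ of order dividing $mh+2$. C.A.~Athanasiadis and
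E.~Tzanaki \cite{AT} proved that $\Delta^m(\Phi)$ and its positive part
$\Delta^m_+(\Phi)$ are shellable. Both are therefore wedges of
$(n-1)$-spheres up to homotopy. The number of spheres is
\begin{equation}
\prod_{j=1}^n \frac{d-(e_j+1)}{e_j+1},
\label{eq:milnor}
\end{equation}
with $d=mh+2$ for the first complex and $d=mh$ for the second
\cite{AT, FR}.

For $m=1$ this topology has a geometric source, since $\Delta^1(\Phi)$
bounds a convex polytope \cite{CFZ}. For $m \ge 2$ the complex is not a
manifold, and a different source is needed. A clue is that
(\ref{eq:milnor}) is the Milnor number of a weighted homogeneous isolated
singularity of degree $d$ in variables of weights $e_j+1$ \cite{MO}.
F.~Chapoton \cite{Ch} has proposed that product formulas of this shape,
Catalan numbers among them, reflect actual singularities. We show that
the generalized cluster complexes themselves lie in the corresponding
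Milnor fibers and carry all of their topology.

Let $W$ act on $V=\CC^n$. Call a homogeneous $W$-invariant polynomial
$f$ of degree $d$ \emph{nondegenerate} if $0$ is its only critical point,
and put $M_f=f^{-1}(1)$. Then $M_f/W$ is the Milnor fiber of $f$ as a
function on $V/W \cong \CC^n$. Multiplication by $e^{2\pi i/d}$ is the
\emph{monodromy} and generates an action of $\ZZ_d$. Our main result is
the following.

\begin{theorem}
Nondegenerate invariants of degrees $mh+2$ and $mh$ exist.
\begin{enumerate}
\itemsep=0pt
\item[(i)] If $f$ is nondegenerate of degree $mh+2$, then
$\Delta^m(\Phi)$ embeds in $M_f/W$ as a strong deformation retract on
which the monodromy acts as $\rR_m$. Its preimage is a
$(W \times \ZZ_{mh+2})$-equivariant strong deformation retract of $M_f$.

\item[(ii)] If $f$ is nondegenerate of degree $mh$, then
$\Delta^m_+(\Phi)$ embeds in $M_f/W$ as a strong deformation retract. Its
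preimage is a $W$-equivariant strong deformation retract of $M_f$.
\end{enumerate}
\label{thm:main}
\end{theorem}

For example, $\Delta^2(A_2)$ is a graph with 8 vertices and 12 edges. It
is a spine of the Milnor fiber $x^4+xy^2=1$ of the singularity $D_5$.

The theorem is derived from a result which is not restricted to Fuss
parameters. In Section \ref{fan} we attach an explicit polyhedral cone
$K_u \subset V$ to each noncrossing partition $u$, that is, to each
element below a Coxeter element $\gamma$ in absolute order. We show that
every $W$-orbit contains a unique sum
\begin{equation}
x = \sum_{j=1}^r e^{i\psi_j} k_j, \qquad k_j \in K_{u_j},
\label{eq:sum}
\end{equation}
with nonzero terms, $0 \le \psi_1 < \cdots < \psi_r < 2\pi/h$ and
$u_r \cdots u_1$ a length-additive factorization of a noncrossing
partition.

\begin{theorem}
Let $b$ be a positive integer coprime to $h$, and let $\lambda_b \ne 0$
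be a linear form on $V$ with $\lambda_b \circ \gamma^{-1} =
e^{2\pi i b/h} \lambda_b$. There exist a nondegenerate invariant $F$ of
degree $b+1$ and a homeomorphism $\Psi$ of $V$, commuting with $W$ and
with scalars of modulus one, such that for all sums {\rm (\ref{eq:sum})}
\[ F(\Psi(x)) = \sum_{j=1}^r e^{i(b+1)\psi_j} \lambda_b(k_j). \]
\label{thm:model}
\end{theorem}

Such a form $\lambda_b$ exists whenever $b \equiv \pm 1 \pmod h$, and for
all $b$ coprime to $h$ if $W$ is a Weyl group.

We compare these results with earlier work. Combinatorial models of
Milnor fibers were known for two other invariants of $W$. For the
quadratic invariant the model is the Coxeter complex (see \cite{Mi} for
analogues), and for the discriminant it was found by T.~Brady, M.~Falk
and C.~Watt \cite{BFW}. Up to conventions, the preimages in Theorem
\ref{thm:main} are the complexes of cluster parking functions of
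T.~Douvropoulos and M.~Josuat-Verg\`es \cite{DJ2}. They showed that these
are wedges of $(mh \pm 1)^n$ spheres, and these numbers now become the
Milnor numbers of $f$ on $V$.

Several ideas in the proof are borrowed. The sums (\ref{eq:sum}) imitate
Harder-Narasimhan filtrations \cite{Br} and D.~Bessis's description of
$V/W$ by labeled configurations of points \cite{Be2}. In type $A$ the
cones $K_u$ are dual to cones of expansive motions \cite{RSS}. We use the
affine structures of W.~Couwenberg, G.~Heckman and E.~Looijenga
\cite{CHL}, whose coordinates are B.~Dubrovin's twisted periods
\cite{Du}, and we deform them as in the Ehresmann-Thurston principle. In
type $A$ these structures were related to flat surfaces and stability
conditions by A.~Ikeda and Y.~Qiu \cite{Ik, IQ}.

Section \ref{pre} collects background and two positivity properties of
the Coxeter plane. Section \ref{fan} establishes (\ref{eq:sum}). Theorems
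\ref{thm:model} and \ref{thm:main} are proved in Sections \ref{model} and
\ref{proof}, and Section \ref{enum} treats enumerative consequences.

\section{Background}
\label{pre}

Roots are scaled so that $(\alpha,\alpha)=2$, and the inner product is
extended bilinearly to $V$. The reflection in the mirror $\alpha^\perp$
is $R(\alpha)$. A \emph{flat} is an intersection of mirrors, and the flat
of a point is the smallest one containing it. The points with a given
flat form a \emph{stratum}, and $V^\circ$ is the open stratum.
Multiplications by scalars $e^{is}$ are called \emph{rotations}. We set
$\omega=2\pi/h$ and $\zeta=e^{i\omega}$.

\subsection{Noncrossing partitions.}
Split the simple roots into two sets $\Pi_+$ and $\Pi_-$ of pairwise
orthogonal roots. Let $\gamma_\pm$ be the products of the corresponding
reflections and let $\gamma=\gamma_+\gamma_-$. Write $\ell_T$ for
reflection length, and $u \preceq w$ if $\ell_T(u)+\ell_T(u^{-1}w) =
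\ell_T(w)$. We call a product $u_r \cdots u_1$ \emph{reduced} if it is
$\preceq \gamma$ and has length $\sum \ell_T(u_j)$. It stays reduced if
its factors are replaced by smaller elements.

We use the following standard facts \cite{Ar, Be1, BW}. For $u \preceq
\gamma$, the image $U_u$ of $1-u$ has dimension $\ell_T(u)$, the
\emph{rank} of $u$. Below $\gamma$, the order $\preceq$ is inclusion of
these spaces, and all reflections lie below $\gamma$. The element $u$ is
a Coxeter element of the reflection group $W_u$ of $\Phi_u=\Phi \cap
U_u$, and every shortest factorization of $u$ into reflections generates
$W_u$. We call $u \ne 1$ \emph{irreducible} if $\Phi_u$ is. Thus a
reduced product of two irreducible elements is irreducible unless their
root systems are orthogonal, in which case they commute.

\subsection{The Coxeter plane.}
Define \emph{columns} $C_j \subset \Phi$, for $j \in \ZZ$, by
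$C_0=-\Pi_-$, $C_1=\Pi_+$ and $C_{j+2}=\gamma C_j$. By \cite{St}, the
columns $C_1,\dots,C_h$ partition $\Phi^+$, we have $C_{j+h}=-C_j$, and
there is a linear form $p$ on $V$ such that
\[ p \circ \gamma = \zeta p, \qquad
p(\beta) \in \RR_{>0}\, e^{\pi i j/h} \ \text{ for } \beta \in C_j. \]
Following \cite{BW} up to a scalar, let $\mu=(1-\gamma)^{-1}$. Put
$\langle x,y \rangle = (\mu(x),y)$ and $V_u=\mu(U_u)$. Since $\mu$ and
its transpose add up to $1$, we have $\langle \alpha,\alpha \rangle=1$
for roots $\alpha$. Let $\Gamma \subset \CC$ be the closed convex sector
$0 \le \arg z \le \pi-\omega$.

\begin{lemma}
Let $u=u_2u_1$ be reduced.
\begin{enumerate}
\itemsep=0pt
\item[(i)] The space $V_u=V_{u_1} \oplus V_{u_2}$ is the fixed space of
$u^{-1}\gamma$. Moreover $\langle U_{u_2},U_{u_1} \rangle=0$, and
$\langle x,y \rangle = ((1-u)^{-1}x,y)$ on $U_u$.
\item[(ii)] We have $\langle \alpha,\beta \rangle\,
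\overline{p(\alpha)}\, p(\beta) \in \Gamma$ for all roots $\alpha,\beta$,
and $\langle \alpha,\beta \rangle=0$ for distinct roots in the same
column.
\item[(iii)] If $\alpha \in \Phi_u$ and $\alpha=a_1+a_2$ with $a_j \in
U_{u_j}$, then $\overline{p(\alpha)}\,p(a_1) \in \Gamma$ and
$\overline{p(\alpha)}\,p(a_2)$ lies in the conjugate sector
$\overline{\Gamma}$.
\end{enumerate}
\label{lem:phase}
\end{lemma}

\begin{proof}
(i) If $u^{-1}\gamma$ fixes $x$, then $(1-\gamma)x=(1-u)x \in U_u$.
Comparing dimensions gives the first claim, and the last one follows.
Since $u_1 \preceq u_2^{-1}\gamma$, the space $U_{u_1}$ is orthogonal to
$V_{u_2}$.

(ii) Replacing $(\Pi_+,\Pi_-)$ by $(-\Pi_-,\gamma_-\Pi_+)$ preserves
$\gamma$ and shifts the columns by one. So we may assume that $\alpha \in
\Pi_+$ and $\beta \in \Phi^+$. By (i), $\mu(\alpha)$ is orthogonal to the
other simple roots. Hence $\langle \alpha,\beta \rangle$ is the
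coefficient of $\alpha$ in $\beta$. It is nonnegative, and vanishes on
$C_h=\Pi_-$ and on $C_1 \sm \{\alpha\}$.

(iii) Let $\phi: \CC \to \RR$ be real linear and nonnegative on $\Gamma$.
Define real vectors $y,z \in U_{u_1}$ by $(1-u_1)y=a_1$ and by
$(z,\beta)=\phi(\overline{p(\alpha)}p(\beta))$ for $\beta \in
\Phi_{u_1}$. For such $\beta$ we have $(y,\beta)=\langle \alpha,\beta
\rangle$ by (i), so $(y,\beta)(z,\beta) \ge 0$ by (ii). Thus $y$ and $z$
lie in a common closed chamber of $W_{u_1}$, which implies $(y,z) \ge
(u_1y,z)$. This says that $\phi(\overline{p(\alpha)}p(a_1)) \ge 0$, and
the first claim follows. For the second, argue in $U_{u_2}$ with
$(1-u_2^{-1})y=a_2$, so that $(y,\beta)=\langle \beta,\alpha \rangle$.
\end{proof}

\subsection{Generalized cluster complexes.}
\label{pre:cluster}
The vertices of the flag complex $\Delta^m(\Phi)$ are the negative simple
roots and the colored positive roots $\alpha^c$, with $1 \le c \le m$.
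The latter span $\Delta^m_+(\Phi)$. Assign \emph{level} $0$ to $-\Pi_-$,
level $mh+1$ to $-\Pi_+$, and level $j+(c-1)h$ to $\alpha^c$ if $\alpha
\in C_j$ and $1 \le j \le h$. Up to sign, the roots of level $j$ are
those of $C_j$. The definition of $\rR_m$ in \cite{FR} then reads as
follows. A vertex with root $\pm\beta$ and level $j$ goes to the one with
root $\pm\beta$ and level $j+h$, if $j+h<mh+2$. Otherwise it goes to the
one with root $\pm\gamma^{-1}\beta$ and level $j+h-(mh+2)$.

\begin{theorem}
\begin{enumerate}
\itemsep=0pt
\item[(i)] {\rm (\cite{Tz}; see \cite[Section 2.4]{AT})} A set of
vertices is a face of $\Delta^m(\Phi)$ if and only if the product of
their reflections, with levels weakly decreasing from left to right, is
reduced.
\item[(ii)] {\rm (\cite{BW})} For $1 \ne u \preceq \gamma$, the faces of
the subcomplex $\Delta_+(u)$ of $\Delta^1_+(\Phi)$ induced on $\Phi_u
\cap \Phi^+$ span a simplicial fan which subdivides the cone generated by
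these roots. In particular $\Delta_+(u)$ is a ball. \qed
\end{enumerate}
\label{thm:known}
\end{theorem}

By Lemma \ref{lem:phase}, the condition in (i) says that $\langle
\beta',\beta \rangle=0$ whenever $\beta'$ has higher level than $\beta$.

\section{A fan of noncrossing partitions}
\label{fan}

Let $\lambda=p \circ (1-\gamma)$, and let $\bar\lambda$ be the linear
form with the conjugate coefficients. For $\alpha \in \Phi$ put
$v_\alpha = v_{-\alpha} = \overline{p(\alpha)}\, \mu(\alpha)$. Then
\begin{equation}
\lambda(v_\alpha)=|p(\alpha)|^2, \qquad
\bar\lambda(v_\alpha)=\overline{p(\alpha)}^{\,2}, \qquad
\gamma^{-1}(\zeta v_\alpha)=v_{\gamma^{-1}\alpha}.
\label{eq:v}
\end{equation}
Let $K_u \subset V_u$ be the real convex cone generated by the $v_\alpha$
with $\alpha \in \Phi_u$. The form $\lambda$ is positive on $K_u \sm
\{0\}$. For an interval $I=[\theta,\theta']$ with $0<\theta'-\theta<
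\omega$, define the \emph{slab}
\[ S_u(I) = e^{i\theta}K_u + e^{i\theta'}K_u. \]
It is a pointed cone of full dimension in $V_u$, and it contains
$e^{i\psi}K_u$ for $\psi \in I$.

\begin{lemma}
Let $u \preceq \gamma$ have rank $r \ge 1$. Let $u=u_2u_1$ range over its
reduced factorizations, and write $x=x_1+x_2$ with $x_j \in V_{u_j}$.
\begin{enumerate}
\itemsep=0pt
\item[(i)] If $u$ is irreducible, then $\dim K_u=2r-1$. If also $r \ge
2$, the facets of $K_u$ are the cones $K_{u_1}+K_{u_2}$ with $u_1$ and
$u_2$ irreducible.
\item[(ii)] The facets of $S_u(I)$ are the \emph{lower} facets
$e^{i\theta}K_{u_1}+S_{u_2}(I)$ with $u_1$ irreducible, and the
\emph{upper} facets $S_{u_1}(I)+e^{i\theta'}K_{u_2}$ with $u_2$
irreducible. The corresponding inequalities are
$\Im(e^{-i\theta}\lambda(x_1)) \ge 0$ and $\Im(e^{-i\theta'}\lambda(x_2))
\le 0$.
\end{enumerate}
\label{lem:facets}
\end{lemma}

\begin{proof}
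We use induction on $r$, proving (i) before (ii). By Lemma
\ref{lem:phase} (iii), the stated inequalities hold on $S_u(I)$, and
$\Im \lambda(x_1) \ge 0$ holds on $K_u$. They are equalities on the
listed cones, which we call candidates. Candidates have dimension $2r-2$
in (i) and $2r-1$ in (ii). At least one exists; in (i), split off a leaf
of the Coxeter diagram of $W_u$.

It suffices to show that every facet of a candidate lies in two
candidates with different spans. Indeed, this forces $\dim K_u=2r-1$ in
(i), since $\Im\lambda$ vanishes on $K_u$. It also shows that each
candidate fills the facet containing it, and that all adjacent facets are
candidates.

Consider first a facet obtained by dropping a summand which is a ray.
Write $u=wR(\alpha)=R(\alpha')w$, where $w$ is the remaining factor and
$\alpha'=w\alpha$. As $\alpha'-\alpha \in U_w$, we have $\langle
\alpha',\alpha \rangle=1$. By Lemma \ref{lem:phase} (ii), $v_{\alpha'}$
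is congruent modulo $V_w$ to a positive multiple of $e^{i\delta}v_\alpha$
with $0 \le \delta \le \pi-\omega$. Moreover $\delta=0$ only if
$\alpha'=\alpha$, that is, if $\alpha$ is orthogonal to $U_w$. The two
factorizations give two candidates. Their spans differ because
$0<\delta<\pi$ in (i), and because $0<\delta+\theta'-\theta<\pi$ in (ii).

Any other facet of a candidate in (i) is $K_{w_1}+K_{w_2}+K_{w_3}$, where
$u=w_3w_2w_1$ and all factors are irreducible. Since $u$ is irreducible,
there are two ways to merge two factors into an irreducible one, possibly
after commuting an orthogonal pair. The candidate in which $w_j$ stays
alone spans the subspace on which $\Im\lambda$ vanishes both at $x$ and
at its $j$th component. So the two spans differ.

Any other facet of a candidate in (ii) is the sum of a slab and two
rotated cones $K_{w_1}$ and $K_{w_2}$, with $w_1,w_2$ irreducible. If
these sit at different ends of $I$, or if $\Phi_{w_1}$ is orthogonal to
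$\Phi_{w_2}$, either one can be absorbed in the slab. Otherwise one of
them can be absorbed, or the two can be merged. Let $y_j$ be the value of
$\Im\lambda$ on the component in $V_{w_j}$, rotated back. The spans are
cut out by two different equations among $y_1=0$, $y_2=0$ and
$y_1+y_2=0$.
\end{proof}

Fix a subdivision $0=\theta_0<\cdots<\theta_l=\omega$ with $l \ge 2$, and
let $I_j=[\theta_{j-1},\theta_j]$. A \emph{cell} is a direct sum
\[ S_{u_1}(I_1)+\cdots+S_{u_l}(I_l), \qquad
\gamma=u_l \cdots u_1 \text{ reduced}, \]
where factors equal to $1$ are allowed. If $\gamma=wu$ is reduced, we call
$g=\gamma^{-1}u$ a \emph{shift}. By Lemma \ref{lem:phase} (i), it is the
identity on $V_u$ and equals $\gamma^{-1}$ on $V_w$. By (\ref{eq:v}), it
maps $e^{i(\psi+\omega)}K_w$ onto $e^{i\psi}K_{w'}$, where $\gamma=uw'$.

Each facet of a cell is a sum of slabs and one cone $e^{i\theta_j}K_w$
with $w$ irreducible. If $0<j<l$, we pair it, by the identity map, with
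the same facet of the cell obtained by moving $w$ to the other side of
$\theta_j$. If $j=l$, we pair it by the shift with a facet having $j=0$.
By Lemma \ref{lem:facets} (ii), each pairing places its two cells on
opposite sides of the facet. We also note that, by Lemma \ref{lem:phase}
(ii),
\begin{equation}
p(\beta)\,(e^{i\psi}v_\alpha,\beta) \in e^{i\psi}\Gamma
\qquad \text{for all } \alpha,\beta \in \Phi.
\label{eq:half}
\end{equation}

\begin{proposition}
The cones $wC$, for $w \in W$ and cells $C$, are distinct and are the
maximal cones of a complete fan in $V$. Two points of cells lie in the
same orbit if and only if they are related by a sequence of pairings.
\label{prop:fan}
\end{proposition}

\begin{proof}
The identity pairings connect all cells. The shifts generate $W$, since
they include all reflections. We apply Poincar\'e's polyhedron theorem
\cite{EP} in the unit sphere of $V$. It yields the result provided that,
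for each face of codimension two, the dihedral angles along its cycle of
pairings add up to $2\pi/k$, where the cycle transformation fixes the
face pointwise and has order $k$. By Lemma \ref{lem:facets} there are two
kinds of such faces.

A face of the first kind has two summands $e^{i\theta_j}K_w$ with $w$
irreducible, and spans $V$ over $\CC$. The cells in its cycle arise by
moving each of these summands to one side, so there are at most four. The
cycle transformation fixes the face, hence is the identity. The angle sum
is then a positive multiple of $2\pi$ which is less than $4\pi$.

A face of the second kind is a sum of slabs spanning a mirror
$\beta^\perp$. Its cycle consists of $l$ cells, obtained by inserting the
missing reflection in each slab in turn. The cycle transformation is
$R(\beta)$, so the angle sum is an odd multiple of $\pi$. The form
$(\,\cdot\,,\beta)$ maps these cells to consecutive sectors, in
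counterclockwise order. By (\ref{eq:half}) they all lie in one closed
half-plane, so the sum is $\pi$.
\end{proof}

An \emph{ordered sum} is an expression (\ref{eq:sum}) with $u_r \cdots
u_1$ reduced and $0 \le \psi_1 \le \cdots \le \psi_r \le \omega$. It is
\emph{normal} if its terms are nonzero and $\psi_1<\cdots<\psi_r<\omega$.

\begin{proposition}
\begin{enumerate}
\itemsep=0pt
\item[(i)] Every point of a slab $S_u(I)$, with $I \subset [0,\omega]$,
is an ordered sum with angles in $I$ and $u_r \cdots u_1 \preceq u$.
\item[(ii)] Every $W$-orbit contains exactly one normal sum, and its
pairs $(\psi_j,k_j)$ are unique.
\item[(iii)] Let $x$ be a normal sum with the $u_j$ chosen minimal. Then
the flat of $x$ is $V_{u_r \cdots u_1}$. If $\psi_1>0$, then for every
fine enough subdivision avoiding the $\psi_j$, the point $x$ is in the
relative interior of a face which is a sum of slabs and spans this flat.
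\end{enumerate}
\label{prop:normal}
\end{proposition}

\begin{proof}
(i) Take the largest $\psi \in I$ such that $x \in e^{i\psi}K_u +
e^{i\theta'}K_u$. If $\psi<\theta'$, then $x$ lies on a lower facet of
$S_u([\psi,\theta'])$, since the upper inequalities do not involve
$\psi$. Now use induction on the rank.

(ii) Existence follows from (i) and Proposition \ref{prop:fan}, after
shifting terms of angle $\omega$ and merging terms of equal angle.

For uniqueness we need an observation. Suppose that a facet of $S_u(I)$,
say a lower one, contains $e^{i\psi}k$, where $\psi$ is interior to $I$
and $k$ is a positive combination of some $v_\alpha \in K_u$. Then it
contains both $e^{i\theta}v_\alpha$ and $e^{i\theta'}v_\alpha$ for each
of them. The first component of $v_\alpha$ therefore lies in $K_{u_1}$
and is killed by $\lambda$, so it is zero. Thus $k \in K_{u_2}$, and the
point lies in the slab summand of the facet.

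Given two normal sums in one orbit, rotate both slightly so that all
angles are positive. Choose a subdivision which avoids their angles and
separates distinct ones. The terms of each sum are then its components
in a cell. By the observation, pairings change neither such a point nor
its components. So the sums coincide, by Proposition \ref{prop:fan}.

(iii) We may assume $\psi_1>0$. By the observation and minimality, $x$
is in the relative interior of the sum of the slabs of the $u_j$. So it
is a positive combination of all generators of that face, whose angles
are less than $\omega$. By (\ref{eq:half}), a mirror containing $x$
contains all of these generators.
\end{proof}

\section{Proof of Theorem \ref{thm:model}}
\label{model}

We stretch the angles in (\ref{eq:sum}) to obtain new complex structures
on $V^\circ$, and then prove that they are isomorphic to the usual one.
Throughout, $\nu$ is a complex parameter, $q=e^{2\pi i\nu}$ and
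$\kappa=1+\nu h$, and we assume $\Re\kappa>0$.

\subsection{Stretching the angles.}
For an ordered sum $x$ put
\[ Z_\nu(x)=\sum_j e^{i\kappa\psi_j}k_j. \]
Take subdivisions so fine that the intervals $\Re(\kappa)I_j$ are shorter
than $\omega$. By Proposition \ref{prop:normal}, $Z_\nu$ maps each cell
bijectively, face by face, onto the cone $\sum_j S_{u_j}(\Re(\kappa)I_j)$.
It is a homeomorphism, because ordered sums with at most $n$ terms and
bounded $\sum \lambda(k_j)$ form a compact family. In these coordinates
the shift of $\gamma=wu$ becomes the linear map
\begin{equation}
g_\nu = 1 \text{ on } V_u, \qquad g_\nu=q^{-1}\gamma^{-1} \text{ on } V_w.
\label{eq:g}
\end{equation}

Consider the maps $y \mapsto e^{-i\kappa s}Z_\nu(e^{is}wy)$, for $s \in
\RR$ and $w \in W$, defined where $e^{is}wy$ is a normal sum with
positive angles. By Proposition \ref{prop:normal} (iii), they give local
charts on every stratum. A rotated normal sum is made normal again by
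shifts, so the transition maps are products of maps $g_\nu^{\pm1}$. Each
stratum thus becomes a complex affine manifold, and these structures are
invariant under $W$ and rotations. Let $Y_\nu$ denote $V^\circ$ with this
structure. Note that $Y_0$ is the usual one.

We also write $Z_\nu$ for the developing map on the universal cover of
$V^\circ$. Its monodromy is a linear representation of the braid group
$\pi_1(V^\circ/W)$, holomorphic in $\nu$. By the proof of Proposition
\ref{prop:fan}, a positive half-turn around a mirror acts by a conjugate
of some $g_\nu^{-1}$ with $w$ a reflection. This map fixes a hyperplane
and has determinant $-q$. So the monodromy factors through the Hecke
algebra $H_q(W)$ with relations $(T_s-1)(T_s+q)=0$.

We now describe the structure near a point $y_0$ with flat $A$ and
stabilizer $P$. By symmetry we may assume that $y_0$ is a normal sum with
positive angles, interior to a face which spans $A$. The maximal cones
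containing this face are identified by $Z_\nu$ with convex cones, glued
by linear maps which fix $A$ pointwise. Adding $A$ to each of them gives
a finite complex of cones $T_\nu$. A neighborhood of $y_0$ is identified
with a neighborhood of $Z_\nu(y_0)$ in $T_\nu$, continuously in $\nu$.
Translations by $A$ and the dilations
\[ \delta_{a,t}(z)=a+t(z-a) \qquad (a \in A,\ t>0) \]
are affine automorphisms of $T_\nu$ which preserve strata. Using the
barycentric subdivision of $T_\nu/A$, choose a piecewise linear function
$N$ on $T_\nu$ which is invariant under $A$, positive off $A$ and
continuous in $\nu$.

Call a function on an open subset of $V$ \emph{$\nu$-holomorphic} if it
is continuous, and holomorphic at the points of $Y_\nu$. It is then
holomorphic on every stratum, since its restriction to $A$ is a locally
uniform limit of restrictions to translates of $A$.

\begin{lemma}
Suppose that the Poincar\'e polynomial of $P$ does not vanish at $q$.
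Then $A$ is the fixed space of the local monodromy at $y_0$. Near $y_0$
there is a $\nu$-holomorphic map $\pi_\nu$ to $A$, continuous in $\nu$,
which is linear on the cones of $T_\nu$ and equals $Z_\nu$ on the stratum
of $y_0$.
\label{lem:proj}
\end{lemma}

\begin{proof}
The local monodromy factors through $H_q(P)$. The element
\[ \sum_{w \in P} q^{-\ell(w)}T_w \Big/ \sum_{w \in P} q^{-\ell(w)}, \]
where $\ell$ is Coxeter length, acts as an invariant projection onto the
fixed space, which contains $A$. Its rank is constant on the connected
set of admissible $\nu$, and equals $\dim A$ at $\nu=0$. Let $\pi_\nu$ be
its composition with $Z_\nu$.
\end{proof}

\subsection{The Dunkl connection.}
The formula
\[ \nabla^\nu_\xi \eta = \partial_\xi\eta + \nu \sum_{\alpha \in \Phi^+}
\frac{(\alpha,\xi)(\alpha,\eta)}{(\alpha,x)}\,\alpha \]
defines a flat, torsion-free, $W$-invariant connection on $V^\circ$
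\cite{CHL}, hence an affine structure. The Euler field $E$ satisfies
$\nabla^\nu E=\kappa \cdot {\rm id}$. Expressing $E/\kappa$ in a parallel
frame therefore gives a developing map $D_\nu$, homogeneous of degree
$\kappa$ and holomorphic in $\nu$. The residue along a mirror has rank at
most one and trace $2\nu$. So for $2\nu \notin \ZZ$ a half-turn acts as a
complex reflection with eigenvalue $e^{\pi i(2\nu+1)}=-q$. By continuity,
the monodromy factors through $H_q(W)$ for all $\nu$.

\begin{lemma}
Let $x_0$ have flat $A$ and stabilizer $P$, and let $h_j$ be the Coxeter
numbers of the components of $P$.
\begin{enumerate}
\itemsep=0pt
\item[(i)] Every $a \in A$ is the value at $x_0$ of a $P$-invariant
parallel vector field which is holomorphic near $x_0$ and depends
holomorphically on $\nu$.
\item[(ii)] If $e$ is a $P$-invariant holomorphic field with
$\nabla^\nu e={\rm id}$ and $e(x_0)=0$, then the eigenvalues of its
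linear part at $x_0$ have positive real part.
\end{enumerate}
\label{lem:fields}
\end{lemma}

\begin{proof}
(i) Let $\vartheta$ be the Euler field centered at $x_0$. Then
$\nabla^\nu_\vartheta=\partial_\vartheta+J+O(x-x_0)$, with holomorphic
coefficients, where $J$ is $0$ on $A$ and $\nu h_j$ on the span of the
$j$th component. Since $k+J$ is invertible for $k \ge 1$, the equation
$\nabla^\nu_\vartheta\xi=0$ has a unique power series solution with
$\xi(x_0)=a$. It converges, as the equation has a simple pole on each
line through $x_0$. It is $P$-invariant by uniqueness.

Expand the vector-valued form $\nabla^\nu\xi$ in homogeneous terms,
giving $dx$ weight one. There is no term of weight zero, because $a \in
A$. By flatness the covariant Lie derivative of this form along
$\vartheta$ vanishes. A lowest term, of weight $k$, would thus be killed
by $k+J$. Hence $\nabla^\nu\xi=0$.

(ii) The linear part commutes with $P$, so it preserves $A$ and is a
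scalar $c_j$ on the span of the $j$th component. Evaluating $\nabla^\nu
e={\rm id}$ at $x_0$ shows that it is the identity on $A$ and that
$c_j(1+\nu h_j)=1$. Finally $\Re(1+\nu h_j)>0$, since $h_j \le h$.
\end{proof}

\subsection{Comparison of the two structures.}
Call $\nu$ \emph{good} if some homeomorphism $\Psi$ of $V$, commuting
with $W$ and with rotations, restricts to an isomorphism of complex
affine manifolds from $Y_\nu$ to $(V^\circ,\nabla^\nu)$. Such a map
preserves every stratum. Being holomorphic and commuting with rotations,
it satisfies $\Psi(ty)=t^{1/\kappa}\Psi(y)$ for $t>0$.

Let $\nN$ be the set of $\nu$ for which $H_q(W)$ is semisimple and the
Poincar\'e polynomial of $W$ does not vanish at $q$. Both conditions hold
at $q=1$ and exclude finitely many $q$. Hence $\nN$ is open, connected
and dense in the half-plane $\Re\kappa>0$. It contains the good value
$0$.

\begin{proposition}
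If $\nu_0 \in \nN$ is good, then so are all nearby $\nu$.
\label{prop:open}
\end{proposition}

\begin{proof}
Identify universal covers and braid groups by means of $\Psi$. Positive
half-turns correspond, since $\Psi$ preserves mirrors and commutes with
rotations. Normalize $D_{\nu_0}$ so that $D_{\nu_0} \circ \Psi =
Z_{\nu_0}$. The monodromies of $D_\nu$ and $Z_\nu$ are holomorphic
families of $H_q(W)$-modules which agree at $\nu_0$. Averaging the
identity map with a separability idempotent gives an isomorphism between
them, holomorphic near $\nu_0$. So we may assume that they are equal.

For $y \in V^\circ$, the equation
\begin{equation}
D_\nu(\Psi_\nu(y))=Z_\nu(y), \qquad \Psi_{\nu_0}=\Psi,
\label{eq:lift}
\end{equation}
now has a unique continuous solution for $\nu$ in a small disc. It is
independent of the lift of $y$, commutes with $W$ and rotations, and is
homogeneous.

We claim that every $y_0 \ne 0$ has a neighborhood on which, for $\nu$ in
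a single disc, $\Psi_\nu(y)$ extends continuously in $(\nu,y)$ and maps
each stratum to itself by a local homeomorphism. We use induction on the
codimension of the flat $A$ of $y_0$, the case $A=V$ being clear.

Let $x_0=\Psi(y_0)$ and $a_0=Z_{\nu_0}(y_0)$. In the coordinates $D_\nu$,
the fields of Lemma \ref{lem:fields} (i) are constant vectors fixed by
the local monodromy. By Lemma \ref{lem:proj} and a dimension count, they
are all the vectors of $A$. Hence, for $a \in A$, the field $e_{\nu,a}$
with coordinates $D_\nu-a$ is holomorphic near $x_0$ and $P$-invariant.

The map $\Psi$ carries $\delta_{a_0,t}$ to the flow of $e_{\nu_0,a_0}$ at
time $\log t$. So $x_0$ is a zero of this field, and it is a source by
Lemma \ref{lem:fields} (ii). For $(\nu,a)$ near $(\nu_0,a_0)$, the field
$e_{\nu,a}$ therefore has a zero $x(\nu,a)$, holomorphic in $(\nu,a)$,
onto which its backward flow uniformly contracts a fixed ball $B$ around
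$x_0$. This zero is fixed by $P$, so it lies in $A$.

Fix a small $\varepsilon>0$. A point $y \notin A$ near $y_0$ can be
written uniquely as $\delta_{a,t}(y')$ with $a=\pi_\nu(y)$,
$N(y')=\varepsilon$ and $t \le 1$. The points $y'$ stay in a compact set
of points with larger flats. By induction, $\Psi_\nu$ is defined there,
with values in $B$. Put
\begin{equation}
\Psi_\nu(\delta_{a,t}(y'))=\exp\big((\log t)\,e_{\nu,a}\big)(\Psi_\nu(y')),
\label{eq:cone}
\end{equation}
and put $\Psi_\nu(y)=x(\nu,Z_\nu(y))$ for $y \in A$. This map is
continuous and solves (\ref{eq:lift}) on $V^\circ$. By uniqueness and
density, it agrees with all other local extensions.

By unique path lifting and density, (\ref{eq:cone}) also holds when $y'$
varies with $a$ and $t$ held fixed. So $\Psi_\nu$ is a local
homeomorphism on the larger strata. On $A$, the holomorphic map $a \mapsto
x(\nu,a)$ is injective for $\nu=\nu_0$, hence locally invertible for
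nearby $\nu$. This proves the claim.

By compactness of the unit sphere and homogeneity, $\Psi_\nu$ is a proper
continuous self-map of $V$ for $\nu$ near $\nu_0$. On each stratum it is
a covering homotopic to the homeomorphism $\Psi$, hence a bijection.
\end{proof}

\begin{proposition}
Let $\nu_0$ be a limit of good values $\nu_k$, and suppose that no proper
parabolic subgroup has Poincar\'e polynomial vanishing at
$e^{2\pi i\nu_0}$. Then $\nu_0$ is good.
\label{prop:closed}
\end{proposition}

\begin{proof}
Let $\Psi_k$ be the corresponding homeomorphisms. By Riemann's extension
theorem, $f$ is $\nu_k$-holomorphic exactly when $f \circ \Psi_k^{-1}$ is
holomorphic. We first claim that every neighborhood $O$ of a point $y_0
\ne 0$ contains a neighborhood $O'$ and a compact set $X \subset V^\circ$
such that
\begin{equation}
\sup_{O'}|f| \le \sup_X |f|
\label{eq:max}
\end{equation}
for all large $k$ and all $\nu_k$-holomorphic $f$ on $O$.

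Again we use induction on the codimension of the flat $A$ of $y_0$, and
may assume $A \ne V$. Take a small closed ball $B \subset O$ around
$y_0$. Since $\pi_{\nu_0}$ is injective on $A \cap B$, its fiber through
$y_0$ meets $\partial B$ away from $A$. So there is a compact set $X'
\subset \partial B \sm A$ outside which the fiber of $\pi_{\nu_k}$
through $y$ does not meet $\partial B$, for $y$ near $y_0$ and $k$ large.
Under $\Psi_k$ this fiber becomes an analytic set without isolated
points. The maximum principle gives $|f(y)| \le \sup_{X'}|f|$, and
induction applies to the points of $X'$. This proves (\ref{eq:max}).

Next we show that a bounded sequence of $\nu_k$-holomorphic functions is
equicontinuous at $y_0$. Let $O$ be a small ball and fix $y_*$ in the
connected set $O \cap V^\circ$. On this set the charts converge, so
Montel's theorem applies. Together with (\ref{eq:max}) and the maximum
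principle, it yields $c<1$ such that, for large $k$, the conditions $|f|
\le 1$ on $O$ and $f(y_*)=0$ imply $|f| \le c$ on $O'$. Composing with
automorphisms of a disc, we see that if $f(O)$ lies in a disc of radius
$\rho$, then $f(O')$ lies in one of radius $c\rho$.

Choose $t$ so that the dilation $\delta$ of $T_{\nu_k}$ with ratio $t$
and center $y_0$ maps $O$ into $O'$ for large $k$. By iteration,
$f(\delta^j O)$ lies in a disc of radius $c^j\rho$. For each $j$, the
sets $\delta^jO$ contain a neighborhood of $y_0$ independent of $k$.
Equicontinuity follows.

Now scale $\Psi_k$ so that its maximum norm on the unit sphere is $1$. A
subsequence converges locally uniformly to a nonzero, equivariant,
homogeneous, $\nu_0$-holomorphic map $\Psi$. As $W$ is irreducible, no
$(\alpha,\Psi)$ vanishes identically. By Hurwitz's theorem, none vanishes
anywhere on $V^\circ$. Applying (\ref{eq:max}) to $1/(\alpha,\Psi_k)$
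shows that $(\alpha,y_0) \ne 0$ implies $(\alpha,\Psi(y_0)) \ne 0$.

Thus $\Psi$ preserves strata and is proper. It is surjective, being a
limit of uniformly proper surjections. On each stratum it is a limit of
injective holomorphic maps, and its Jacobian is not identically zero by
surjectivity. So it is injective, by Hurwitz's theorem. Finally, the
property of being affine passes to the limit.
\end{proof}

\smallskip
\noindent \emph{Proof of Theorem \ref{thm:model}.}
By Propositions \ref{prop:open} and \ref{prop:closed}, every point of
$\nN$ is good. Let $\nu=b/h$, so that $\kappa=b+1$ and $q$ has order $h$.
The degrees of a proper parabolic subgroup are less than $h$, because the
Perron eigenvalue $2\cos(\pi/h)$ of the Coxeter diagram drops on passing
to a proper subdiagram. So Proposition \ref{prop:closed} applies, and
$\nu$ is good. Let $\Psi$ be the corresponding homeomorphism.

By (\ref{eq:g}) we have $\lambda_b \circ g_\nu=\lambda_b$. Hence
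$\lambda_b \circ Z_\nu$ extends to a $W$-invariant $\nu$-holomorphic
function $G$ on $V$, with $G(e^{is}y)=e^{i(b+1)s}G(y)$. The function
$F=G \circ \Psi^{-1}$ is entire, and so it is a homogeneous invariant
polynomial of degree $b+1$.

On each stratum $\Psi$ is biholomorphic. In a chart of a nonzero stratum,
$F$ is the restriction of $\lambda_b$ to some $V_u \ne 0$. An eigenvector
of $\gamma$ whose eigenvalue has order $h$ lies on no mirror \cite{Sp}.
So $\lambda_b$ vanishes on no root $\alpha$, and on no $\mu(\alpha)$.
Therefore $dF \ne 0$ away from the origin. \qed

\section{Proof of Theorem \ref{thm:main}}
\label{proof}

Existence of nondegenerate invariants is part of Theorem \ref{thm:model}.
Those of a given degree $d$ form a Zariski open, hence connected, set.
The projective closures of their fibers $M_f$ are smooth and transverse
to the hyperplane at infinity. By Ehresmann's theorem, all these $M_f$
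are $(W \times \ZZ_d)$-equivariantly diffeomorphic. It therefore suffices
to treat the level set $G=1$ of the function $G=F \circ \Psi$.

The set $\Omega=\{\Re G>0\}$ retracts equivariantly onto this level set,
by scaling and rotating. So in each case we shall exhibit a cone on which
$G$ is positive away from $0$, and deform $\Omega$ onto its nonzero part.

\subsection{The complex $\Delta^m(\Phi)$.}
Let $d=mh+2$ and $\lambda_b=\bar\lambda$. Define continuous $(W \times
\ZZ_d)$-invariant functions by
\[ G=\sum_j e^{id\psi_j}\bar\lambda(k_j), \qquad L=\sum_j \lambda(k_j),
\qquad H=L-\Re G \]
on ordered sums. To a vertex with root $\beta$ and level $j$ assign the
vector $e^{ij\omega/d}v_\beta$. Let $\cC$ be the union of the
$W$-translates of the cones spanned in this way by the faces of
$\Delta^m(\Phi)$.

By Theorem \ref{thm:known} (i), the points of these cones are normal
sums, once terms of equal level are merged. The vectors $v_\beta$ of one
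level are linearly independent. So Proposition \ref{prop:normal} (ii)
identifies $\cC/W$ with the cone over $\Delta^m(\Phi)$. Multiplication by
$e^{2\pi i/d}$ raises levels by $h$, and a shift lowers a level by $d$
while applying $\gamma^{-1}$ to the root. By Section \ref{pre:cluster},
the monodromy acts as $\rR_m$.

By (\ref{eq:v}), a vector $e^{i\psi}v_\alpha$ contributes
$|p(\alpha)|^2\big(1-\cos(d\psi-2\arg p(\alpha))\big)$ to $H$. This
vanishes exactly when $\psi=j\omega/d$ and $\pm\alpha \in C_j$ for some
integer $j$. Roots occurring in different terms of a normal sum satisfy
the compatibility condition, by Lemma \ref{lem:phase} (i). Hence
\[ H \ge 0 \qquad \text{and} \qquad \cC=\{H=0\}. \]

To deform $\Omega$ we use a second value of the parameter, namely
$\nu=m/2$. We do not need it to be good. Here $\kappa=d/2$ and $q=\pm1$,
so the maps (\ref{eq:g}) are real. The vector field $-i\Im Z_\nu$ is
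therefore well defined on every stratum. In charts, its flow $\varphi_t$
fixes real parts and multiplies imaginary parts by $e^{-t}$. It commutes
with $W$ and with the monodromy, which changes the sign of $Z_\nu$. It
fixes $\cC$ pointwise, since $Z_\nu$ is real there.

\begin{lemma}
The flow $\varphi_t$ is defined for all $t$ and is continuous on $V$.
Along each trajectory, outside a discrete set of times,
\[ L'=-H/2 \qquad \text{and} \qquad H' \le -H. \]
\label{lem:flow}
\end{lemma}

\begin{proof}
Near a point with flat $A$, the field is real linear on each cone of
$T_\nu$ and is tangent to $A$. Choose a piecewise linear retraction $a:
T_\nu \to A$ commuting with translations. Trajectories are straight in
charts. Along them $|N'| \le cN$ for a constant $c$, and $a'$ differs by
at most $cN$ from the value of the field at $a$. The first estimate
prevents a trajectory from reaching a smaller stratum in finite time.
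Applied at the origin, it also prevents escape to infinity. Together, the
two estimates give continuity by Gronwall's inequality.

In the coordinates $Z_\nu$, the ordered sums in a cell with given
$(u_1,\dots,u_r)$ form a semialgebraic set. So, locally, a trajectory
splits into finitely many intervals on which the cell and these elements
are constant. The spaces $V_{u_j}$ are defined over $\RR$, so each term
$z=e^{i\kappa\psi_j}k_j$ then follows the linear flow separately. It
suffices to treat one nonzero term. Write $z=x+iy$ with $x,y$ real, and
put
\[ A=|\lambda(x)|^2, \qquad B=|\lambda(y)|^2, \qquad
C=\Im\big(\lambda(x)\overline{\lambda(y)}\big), \]
so that $C^2 \le AB$. For this term $L=|\lambda(z)|$, and
$G=\lambda(z)\bar\lambda(z)/L$ because $d=2\kappa$. Therefore
\[ L^2=A+B+2C, \qquad \Re G=\frac{A-B}{L}, \qquad H=\frac{2(B+C)}{L}. \]
Since $A'=0$, $B'=-2B$ and $C'=-C$, we get $L'=-H/2$. Using $(B+C)^2 \le
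BL^2$, we also get
\[ H'=-\frac{2(2B+C)}{L}+\frac{2(B+C)^2}{L^3} \le -\frac{2(B+C)}{L}=-H.
\qedhere \]
\end{proof}

\smallskip
\noindent \emph{Proof of Theorem \ref{thm:main} (i).}
By Lemma \ref{lem:flow}, $\Re G=L-H$ does not decrease along the flow. So
$\varphi_t(\Omega) \subseteq \Omega$ for $t \ge 0$. The lemma also gives
$H \circ \varphi_t \le e^{-t}H$ and $L \circ \varphi_t \ge L-H/2$. Since
$H<L$ on $\Omega$, it follows that
\[ H \le 2e^{-t}L \qquad \text{on } \varphi_t(\Omega). \]
The set $\cC$ is a finite union of polyhedral cones, invariant under the
finite linear group $W \times \ZZ_d$. So $\cC \sm \{0\}$ is an
equivariant strong deformation retract of some invariant conical
neighborhood contained in $\Omega$. By compactness of $\{L=1\}$, this
neighborhood contains $\varphi_t(\Omega)$ for large $t$. The flow,
followed by this retraction, is the required deformation. \qed

\subsection{The positive part.}
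Let $d=mh$ and $\lambda_b=\lambda$, so that $G=\sum_j z_j$ with
$z_j=e^{id\psi_j}\lambda(k_j)$. For a reduced product $u_m \cdots u_1$
put
\[ Q(u_1,\dots,u_m)=\sum_{c=1}^m e^{i(c-1)\omega/m}K_{u_c}, \]
and let $\kK$ be the union of the $W$-translates of these convex cones.
They are indexed by D.~Armstrong's generalized noncrossing partitions
\cite{Ar}.

\smallskip
\noindent \emph{Proof of Theorem \ref{thm:main} (ii).}
Write $z^+=\max(\Re z,0)$. For $0<s \le 1$, the map $z \mapsto
z^++s(z-z^+)$ is a positively homogeneous homeomorphism of $\CC$. It
preserves the cyclic order of rays and fixes the positive axis. Apply it
to each $z_j$, by moving $\psi_j$ continuously and rescaling $k_j$. This
preserves the order of the angles and fixes all terms with angle in
$(\omega/m)\ZZ$. So it respects the pairings and defines a
$W$-equivariant homotopy of $V$.

The homotopy extends continuously to $s=0$, where the terms with $\Re z_j
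\le 0$ vanish and the others reach the nearest angle in $(\omega/m)\ZZ$.
It does not decrease $\Re G$. So it is a strong deformation retraction of
$\Omega$ onto $\kK \sm \{0\}$.

Assign the vector $e^{i(c-1)\omega/m}v_\alpha$ to the vertex $\alpha^c$,
and let $\cC_+$ be the union of the cones spanned by the faces of
$\Delta^m_+(\Phi)$. The real linear map $x \mapsto \Re(e^{\pi
i(h+1)/2h}x)$ sends $v_\alpha$ to a positive multiple of $\mu(\alpha)$
for each $\alpha \in \Phi^+$. By Theorem \ref{thm:known} and Proposition
\ref{prop:normal} (ii), $\cC_+$ is therefore a cone over
$\Delta^m_+(\Phi)$ which embeds in $V/W$. By (\ref{eq:half}), a positive
combination of vectors $v_\alpha$ lies in the flat $V_u$ only if all
these $\alpha$ lie in $\Phi_u$. Hence $\cC_+$ meets a nonzero cone
$Q=Q(u_1,\dots,u_m)$ in the cone over the join of the complexes
$\Delta_+(u_c)$. This join is contractible.

Work in the slice $G=1$, where the $Q$ become convex polytopes. By
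Proposition \ref{prop:normal}, each of their points lies in a unique
smallest $Q$, and its stabilizer fixes that $Q$ pointwise. We define a
retraction onto $\cC_+$, mapping each $Q$ into $Q \cap \cC_+$, by
induction on $Q$. It is prescribed on $Q \cap \cC_+$ and on the smaller
polytopes, and it extends because the target is contractible. The
straight-line homotopy to this retraction stays inside each $Q$. So it
extends $W$-equivariantly to $\kK$, which completes the proof. \qed

\section{Enumerative consequences}
\label{enum}

The formulas below are known \cite{AT, DJ1, FR}; for case-free approaches
see \cite{GLTW} and the discussion in \cite{DJ2}. Theorem \ref{thm:main}
derives them all from Milnor numbers. Let $\Delta$ be $\Delta^m(\Phi)$
with $b=mh+1$, or $\Delta^m_+(\Phi)$ with $b=mh-1$, and let
$\widetilde\Delta$ be its preimage in $M_f$. By construction, an open
simplex of $\widetilde\Delta$ with $k$ vertices lies in a stratum of
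dimension $k$.

\begin{corollary}
The complex $\Delta$ is homotopy equivalent to a wedge of spheres whose
number is {\rm (\ref{eq:milnor})} with $d=b+1$. The number $N_A$ of open
simplices of $\widetilde\Delta$ in the stratum of a flat $A \ne 0$ is
$(-1)^{\dim A}\chi_A(-b)$, where $\chi_A$ is the characteristic
polynomial of the arrangement induced on $A$. In particular, $\Delta$ has
$\prod_{j}(b+e_j)/(e_j+1)$ facets.
\end{corollary}

\begin{proof}
The first statement holds for $M_f/W$ by \cite{MO}. The gradient of $f$
at a point of $A$ lies in $A$, so $f|_A$ has an isolated critical point.
Hence $M_f \cap A$ has Euler characteristic $1-(-b)^{\dim A}$. By
equivariance, the same holds for $\widetilde\Delta \cap A$. With $N_0=1$,
this reads
\[ \sum_{A' \subseteq A} (-1)^{\dim A'}N_{A'}=(-b)^{\dim A}. \]
M\"obius inversion gives the second statement. The third follows because
$\chi_V(t)=\prod_j (t-e_j)$ and $W$ acts freely on $V^\circ$.
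\end{proof}

\begin{remark}
{\rm (i) For every $b$ in Theorem \ref{thm:model}, the function $F \circ
\Psi$ is linear on each cell in the coordinates $Z_{b/h}$. So the Milnor
fiber is homeomorphic to an explicit finite complex of convex polyhedra.
We have found a natural simplicial spine only for $b \equiv \pm1 \pmod
h$. For other $b$, such a spine would be a candidate for a rational
associahedron of type $W$.

\smallskip
\noindent
(ii) Our results are topological. The equivalences with Fukaya-Seidel
categories predicted in \cite{Ch} are not proved here. Theorem
\ref{thm:main} suggests that $\Delta^m(\Phi)$ should be the Lagrangian
skeleton underlying them.}
\end{remark}

\end{document}
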